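# Birthday collisions in low-diameter clusters: Θ(√n) probes for local spanning subgraphs and forbidden minors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a local computation algorithm for a connected spanning subgraph with at most $(1+\varepsilon)n$ edges that makes $O(\sqrt n)$ probes per query on every connected bounded-degree graph. The best previous bound was $\tilde O(n^{2/3})$. We also give a one-sided tester for $H$-minor-freeness with $O(\sqrt n)$ probes, proving a conjecture of Benjamini, Schramm and Shapira, and a bipartiteness tester with $O(\sqrt n)$ probes. All three bounds match known lower bounds, with no logarithmic loss.

## 1. Results

Graphs are simple, have vertex set $V=[n]$, and have maximum degree at most $d$, where $d\ge3$. Each vertex has $d$ slots, and each of its neighbours occupies one of them. A *probe* $(v,i)$ returns the neighbour in slot $i$ of $v$, or reports that the slot is empty.

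A graph is *$\varepsilon$-far* from a property if more than $\varepsilon dn$ edges must be changed to obtain the property. A *one-sided tester* always accepts graphs with the property, and rejects $\varepsilon$-far graphs with probability at least $2/3$. Throughout, $0<\varepsilon<1$.

### Local sparse spanning graphs

Levi, Ron and Rubinfeld [LRR] posed the following problem. Given probe access to a connected graph $G$, answer queries "is the edge $e$ in $G^*$?" Here $G^*$ must be a connected spanning subgraph with at most $(1+\varepsilon)n$ edges, determined by $G$ and a shared random string.

They proved that $\Omega(\sqrt n)$ probes per query are necessary, and left the complexity on general graphs open. The best upper bound is $\tilde O(n^{2/3})\,\mathrm{poly}(d/\varepsilon)$, due to Lenzen and Levi [LL]. Later work on local spanners [PRVY, ACLP] did not lower the exponent $2/3$ for subgraphs of near-linear size. Bounds of $\tilde O(\sqrt n)$ were known for expanders and clusterable graphs [LMT, PW].

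**Theorem 1.** There is an algorithm for this problem that makes at most $\mathrm{poly}(d/\varepsilon)\sqrt n$ probes per query. For every random string, the ends of every omitted edge are joined in $G^*$ by a path of length $\mathrm{poly}(d\log n/\varepsilon)$, so $G^*$ is connected. With probability at least $1-e^{-\sqrt n}$, it has at most $(1+\varepsilon)n$ edges.

### Forbidden minors

Benjamini, Schramm and Shapira [BSS] conjectured that $H$-minor-freeness has a one-sided tester with about $\sqrt n$ probes. The conjecture is quoted with $O(\sqrt n)$ in [C+, KSS] and with $\tilde O(\sqrt n)$ in [FLVW].

Czumaj et al. [C+] proved an $\Omega(\sqrt n)$ lower bound whenever $H$ contains a cycle, and an $\tilde O(\sqrt n)$ upper bound when $H$ is a cycle. For general $H$ the best bound is $n^{1/2+o(1)}$, due to Kumar, Seshadhri and Stolman [KSS]. We prove the stronger form of the conjecture.

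**Theorem 2.** Let $r\ge3$, and let $H$ have at most $r$ vertices and at least one edge. Then $H$-minor-freeness has a one-sided tester with $\mathrm{poly}(rd/\varepsilon)\sqrt n$ probes.

A graph that is $\varepsilon$-far from excluding a list of $k$ minors is $\varepsilon/k$-far from excluding one of them. By the Robertson–Seymour theorem, the bound therefore extends to every minor-closed property, including planarity.

### Bipartiteness

Goldreich and Ron proved bounds of $\Omega(\sqrt n)$ [GR02] and $\tilde O(\sqrt n)$ [GR99]. Fei and Rubinfeld [FR] improved the upper bound to $O(\sqrt n\log n)$.

**Theorem 3.** Bipartiteness has a one-sided tester with $\mathrm{poly}(d/\varepsilon)\sqrt n$ probes.

All three theorems concern probe complexity and are optimal in $n$. We have not optimized the polynomial factors or the length of the random string. The stretch in Theorem 1 is a larger power of $\log n$ than in [LL].

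### Method

Our method has parallels with the short cycle decomposition of Liu, Sachdeva and Yu [LSY]. Their insight is that finding short cycles needs only a low-diameter decomposition, not an expander decomposition. They contract subtrees, sparsify the contracted graph, find cycles by a pigeonhole argument at the square-root scale, and pull the cycles back.

Here a low-diameter decomposition appears in the analysis, and a birthday collision between random walks finds short paths.

**Theorem 4.** For $0<\delta<1$ there is a randomized procedure $\mathrm{Connect}_\delta(u,v)$ that makes at most $\mathrm{poly}(d/\delta)\sqrt n$ probes and either fails or returns a $u$–$v$ path of length $\mathrm{poly}(d\log n/\delta)$. Every graph has a vertex partition, cutting at most $\delta n$ edges, such that the procedure succeeds with probability at least $1-\delta$ whenever $u$ and $v$ lie in the same part.

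Theorem 1 combines this with an analogue of the contract-and-sparsify step of [LSY].

Other ingredients have the following sources.

- The entropy argument in Lemma 5 follows Benjamini, Duminil-Copin, Kozma and Yadin [BDKY].
- Lemma 6 uses the standard Cheeger sweep, and Lemma 7 uses the classical second-moment method for intersections of walks.
- Building a minor from colliding walks, with local search as the alternative, is the scheme of [KSS], who credit Kleinberg and Rubinfeld. Our analysis of it is different.

In related recent work on testing constraint satisfaction problems, Yoshida [Y] constructs a partition oracle for arbitrary bounded-degree graphs that certifies paths between equally labelled vertices. We do not use it.

## 2. Walks and their Green function

### Parameters

Each application fixes a number $\gamma\in(0,1)$ and a number $M\ge\max(d,1/\gamma)$. For a large absolute constant $C$, put
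$$\alpha=(M\ln n)^{-C},\qquad \beta=\alpha^{1/4},\qquad \tau=\alpha^2 .$$
We assume $n\ge3$ and $n\ge\alpha^{-20}$. Otherwise $n\le M^{O(1)}$, and the algorithm reads the whole graph and solves its problem exactly.

A quantity is *negligible* if it is at most $\beta(M\ln n)^{c}$ for an absolute constant $c$ independent of $C$. Taking $C$ large makes each of the finitely many negligible quantities below smaller than any required $M^{-O(1)}$.

### Killed walks

A step of the walk picks a uniformly random slot and moves to the neighbour there, staying put if the slot is empty. The transition matrix is the symmetric matrix $P=I-L/d$, where $L$ is the Laplacian.

For $0<\lambda\le1/2$, a *$\lambda$-walk* stops with probability $\lambda$ before each step. Its length $|W|$ counts visited vertices with repetition and is geometric with mean $1/\lambda$. Define
$$K_\lambda=\sum_{t\ge0}(1-\lambda)^tP^t=\Big(\lambda I+\frac{1-\lambda}{d}L\Big)^{-1}.$$
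Then $K_\lambda(x,y)$ is the expected number of visits to $y$ by a $\lambda$-walk from $x$. The law of the walk's last vertex is $h^\lambda_x=\lambda K_\lambda(x,\cdot)$. We abbreviate $K=K_\alpha$ and $h_x=h_x^\alpha$.

The matrix $K_\lambda$ is symmetric and positive definite. Its row sums and its operator norm equal $1/\lambda$. We have $K_\beta\le K$ entrywise. Also $K_\lambda(x,\cdot)$ is maximal at $x$, because
$$K_\lambda(x,y)=K_\lambda(y,x)=\Pr[\text{a $\lambda$-walk from $y$ hits }x]\cdot K_\lambda(x,x).$$

Write $\mathcal E(f,g)=f^{\mathsf T}Lg=\sum_{ab\in E}(f(a)-f(b))(g(a)-g(b))$. For $k=K_\lambda(x,\cdot)$ and any $f:V\to\mathbb R$,
$$\lambda\langle f,k\rangle+\frac{1-\lambda}{d}\,\mathcal E(f,k)=f(x).\tag{1}$$
In particular,
$$\mathcal E(f,k)\le 2d\,f(x)\qquad\text{whenever } f\ge0.\tag{2}$$

**Lemma 5.**

(a) $\sum_{ab\in E}\|h_a-h_b\|_1\le dn\sqrt{\alpha\ln n}$.

(b) For any $U\subseteq V$ and $\eta>0$, at most $\eta n$ vertices $x\in U$ have $h_x^\lambda(U)<\eta$.

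*Proof.* (a) Fix $z$. Apply (1) with $x=z$, $\lambda=\alpha$, and $f=\ln h_z$ on the component of $z$, with $f=0$ elsewhere. We have $f(z)\le0$. The quantity $-\langle f,h_z\rangle$ is the entropy of $h_z$, so it is at most $\ln n$. Hence $\mathcal E(f,h_z)\le2d\alpha\ln n$.

Sum over $z$ and use $h_z(a)=h_a(z)$. This gives
$$\sum_{ab\in E}\big(\mathrm{KL}(h_a\|h_b)+\mathrm{KL}(h_b\|h_a)\big)\le 2d\alpha n\ln n .$$
By Pinsker's inequality, each summand is at least $\|h_a-h_b\|_1^2$. Cauchy–Schwarz and $|E|\le dn/2$ finish the proof.

(b) Let $X$ be the set of these vertices. The matrix $\lambda K_\lambda$ is positive definite and fixes the constant vector. Therefore
$$|X|^2/n\le \mathbf 1_X^{\mathsf T}\lambda K_\lambda\mathbf 1_X=\sum_{x\in X}h^\lambda_x(X)\le\eta|X|.\qquad\square$$

## 3. Small pieces and a core

Let $\Gamma(x)=\{y:K(x,y)\ge\tau\}=\{y:h_x(y)\ge\alpha^3\}$. Then $|\Gamma(x)|\le\alpha^{-3}$. Put $B=25d^4/\gamma^4$.

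**Lemma 6.** The set $V$ can be partitioned into *pieces* and one possibly empty *core* $U$, cutting at most $\gamma n$ edges, so that the following hold.

(a) Each piece $S$ has a *centre* $x\in S$ with $S\subseteq\Gamma(x)$.

(b) For every $x\in U$, we have $\sum_{y\in U}K(x,y)^2\le B$.

(c) For every $x\in U$, we have $h_x^\beta\big(\{y\in U:K_\beta(x,y)\ge4\tau\}\big)\le4\beta d^2\gamma^{-2}\ln n$.

The bound in (b) does not depend on $n$. This is what removes the logarithms from our probe bounds.

*Proof.* Start with $U=V$. As long as there are $x$ and $S$ with $x\in S\subseteq U\cap\Gamma(x)$ and at most $\gamma|S|$ edges between $S$ and $U\setminus S$, remove $S$ from $U$ and make it a piece with centre $x$. This cuts at most $\gamma n$ edges and gives (a).

Now let $U$ be the final set, fix $x\in U$, and write $\|f\|_U^2=\sum_{y\in U}f(y)^2$. Suppose $f\ge0$ is supported in $\Gamma(x)$ and is maximal at $x$. For $t\ge0$, every nonempty set $S_t=\{y\in U:f(y)^2>t\}$ contains $x$ and lies in $\Gamma(x)$. It therefore has more than $\gamma|S_t|$ edges to $U\setminus S_t$. Integrating over $t$ and applying Cauchy–Schwarz,
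$$\gamma\|f\|_U^2\le\sum_{ab\in E(G[U])}|f(a)^2-f(b)^2|\le\sqrt{\mathcal E(f,f)}\cdot\sqrt{2d}\,\|f\|_U .$$
Thus
$$\|f\|_U^2\le 2d\gamma^{-2}\,\mathcal E(f,f).\tag{3}$$

For (b), let $k=K(x,\cdot)$ and $f=\max(k-\tau,0)$. Since $f$ is a nondecreasing 1-Lipschitz function of $k$, inequality (2) gives
$$\mathcal E(f,f)\le\mathcal E(f,k)\le2df(x)\le2d\|f\|_U .$$
By (3), $\|f\|_U\le4d^2/\gamma^2$. Also $\|k-f\|_2^2\le\tau\sum_yk(y)=\tau/\alpha\le1$. Hence $\|k\|_U\le5d^2/\gamma^2$.

For (c), let $k=K_\beta(x,\cdot)$, and put
$$\bar k=\max(k,\tau),\qquad f=\sqrt{\bar k}-\sqrt\tau,\qquad g=\ln(\bar k/\tau).$$
The function $f$ is maximal at $x$, and it is supported in $\Gamma(x)$ because $K_\beta\le K$. Cauchy–Schwarz applied to $\int_b^a t^{-1/2}dt$ gives $4(\sqrt a-\sqrt b)^2\le(a-b)(\ln a-\ln b)$. With (2), this yields
$$4\mathcal E(f,f)\le\mathcal E(g,\bar k)\le\mathcal E(g,k)\le2d\,g(x)\le2d\ln\frac1{\beta\tau}\le 2d\ln n .$$
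By (3), $\|f\|_U^2\le d^2\gamma^{-2}\ln n$. Wherever $k\ge4\tau$ we have $k\le4f^2$, and (c) follows. $\square$

## 4. The collision lemma

Let $1\le Q\le M^{O(1)}$ and $R=\lceil Q\alpha\sqrt n\rceil$. Note that $R\ge\alpha^{-9}$.

The *experiment on $(u,v)$* runs $R$ $\alpha$-walks from $u$ and $R$ from $v$, all independent. It draws their lengths first. It aborts if one length exceeds $\Lambda=\lceil2\alpha^{-1}\ln n\rceil$, or if the sum of the lengths exceeds $4R/\alpha$.

The experiment thus makes at most $8Q\sqrt n$ probes. By a union bound and Chebyshev's inequality, it aborts with probability at most $2R/n^2+1/(2R)$, which is negligible. In the analysis, we regard the walks as defined even if it aborts.

**Lemma 7.** Let $U$ be the core from Lemma 6, and let $M^{-O(1)}\le\mu\le1$. Suppose that
$$h_u(U)\ge\mu\qquad\text{and}\qquad\|h_u-h_v\|_1\le\mu/8 .$$
There is a randomized rule that, given the experiment on $(u,v)$, either fails or selects a walk $W$ from $u$ and a walk $W'$ from $v$ that share a vertex. It fails whenever the experiment aborts, and it has the following properties.

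(a) It fails with probability at most $O(B/(Q\mu)^2)$ plus a negligible term.

(b) For every trajectory $\omega$,
$$\Pr[\text{the rule succeeds and }W=\omega]\le D\cdot\Pr[\text{an $\alpha$-walk from $u$ equals }\omega],$$
where $D=O(\mu^{-1}\ln^3n)$. The same holds for $W'$ and $v$.

The rule is used only in the analysis.

*Proof.* **A set on which both distributions are flat.** Let $U'$ consist of those $z\in U$ with
$$|h_u(z)-h_v(z)|\le h_u(z)/2\qquad\text{and}\qquad h_u(z)\ge\mu/(4n).$$
Each condition excludes $h_u$-mass at most $\mu/4$, so $h_u(U')\ge\mu/2$.

For $j\ge0$, let $\theta_j=2^j\mu/(4n)$ and $A_j=\{z\in U':\theta_j\le h_u(z)<2\theta_j\}$. Since $\sum_{j\ge0}(j+1)^{-2}<2$, some $j$ has $h_u(A_j)\ge\mu/(4(j+1)^2)$. Fix this $j$ and write $A=A_j$ and $\theta=\theta_j$. As $\theta\le1$, we have $j=O(\ln n)$. Therefore
$$\theta|A|\ge\frac{\mu}{8(j+1)^2}=\Omega\Big(\frac{\mu}{\ln^2n}\Big),\qquad \theta^2|A|\ge\frac{2^j\mu^2}{32(j+1)^2n}\ge\frac{\mu^2}{72n}.\tag{4}$$
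Put $\kappa=\theta/\alpha$. For $z\in A$, both $K(u,z)$ and $K(v,z)$ lie in $[\kappa/2,3\kappa]$.

**Counting intersections.** Let $W_1,\dots,W_R$ be the walks from $u$, and $W'_1,\dots,W'_R$ those from $v$. Let $\ell_a(z)$ and $\ell'_b(z)$ count the visits of $W_a$ and $W'_b$ to $z$. Define
$$Z_{ab}=\sum_{z\in A}\ell_a(z)\ell'_b(z),\qquad Z=\sum_{a,b}Z_{ab}.$$
Then $\mathbb EZ\ge R^2\kappa^2|A|/4$.

For $y,z\in A$, the Markov property gives
$$\mathbb E[\ell_a(y)\ell_a(z)]\le K(u,y)K(y,z)+K(u,z)K(z,y)\le6\kappa K(y,z),$$
and the same bound holds for $\ell'_b$. By Lemma 6(b),
$$\mathbb EZ_{11}^2\le36\kappa^2\sum_{y,z\in A}K(y,z)^2\le36\kappa^2B|A| .$$
Since the rows of $K$ sum to $1/\alpha$, each of $\mathbb E[Z_{11}Z_{12}]$ and $\mathbb E[Z_{11}Z_{21}]$ is at most
$$6\kappa(3\kappa)^2\sum_{y,z\in A}K(y,z)\le54\kappa^3|A|/\alpha .$$
The variables $Z_{ab}$ and $Z_{a'b'}$ are independent when $a\ne a'$ and $b\ne b'$. Hence
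$$\operatorname{Var}Z\le36R^2\kappa^2B|A|+108R^3\kappa^3|A|/\alpha .$$
Chebyshev's inequality and (4) give
$$\Pr[Z<\mathbb EZ/2]=O\Big(\frac{B\alpha^2}{R^2\theta^2|A|}+\frac1{R\theta|A|}\Big)=O\Big(\frac{B}{Q^2\mu^2}+\frac{\ln^2n}{R\mu}\Big).$$
The last term is negligible.

**The rule.** Fail if the experiment aborts or if $Z<\mathbb EZ/2$. Otherwise select $(W_a,W'_b)$ with probability $Z_{ab}/Z$. This proves (a).

A trajectory with $|\omega|>\Lambda$ is never selected. For any other possible trajectory, $\mathbb E[Z_{ab}\mid W_a=\omega]\le3\kappa\Lambda$. The probability in (b) is therefore at most
$$\frac2{\mathbb EZ}\sum_{a,b}\mathbb E\big[Z_{ab}\mathbf 1_{W_a=\omega}\big]\le\frac{24\,\alpha\Lambda}{\theta|A|}\Pr[W_1=\omega].$$
By (4), the coefficient is $O(\mu^{-1}\ln^3n)$. The argument for $W'$ is identical. $\square$

## 5. Proofs of Theorems 4 and 3

We use the standard low-diameter decomposition, in the form used by [LSY] (see [MPX]). For $0<\rho<1$, one can delete at most a $\rho$ fraction of the edges of any $n$-vertex graph so that every remaining component has diameter $O(\rho^{-1}\ln n)$.

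**Proof of Theorem 4.** Set $\gamma=\delta/4$, $M=d/\gamma$, $\mu=\gamma/d$ and $Q=C'\mu^{-1}\sqrt{B/\delta}$, where $C'$ is a large absolute constant.

If $u=v$, the procedure returns the trivial path. Otherwise it runs the experiment on $(u,v)$. If a walk from $u$ meets a walk from $v$, it returns a $u$–$v$ path in their union. This path has length at most $2\Lambda$.

To construct the partition, take the pieces of Lemma 6 as parts and subdivide the core in three steps.

1. Make each $x\in U$ with $h_x(U)<\mu$ a singleton part. By Lemma 5(b), this cuts at most $d\mu n=\gamma n$ edges.
2. In the graph induced on the rest of $U$, delete every edge $ab$ with $\|h_a-h_b\|_1>d\sqrt{\alpha\ln n}/\gamma$. By Lemma 5(a), there are at most $\gamma n$ such edges.
3. Apply a low-diameter decomposition to what remains, deleting at most $\gamma n$ more edges. The components have diameter $O(d\gamma^{-1}\ln n)$. Make them parts.

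In total, at most $4\gamma n=\delta n$ edges are cut. All walks and all distributions $h_x$ still refer to the original graph.

Suppose $u$ and $v$ lie in a piece with centre $x$. By symmetry of $K$, we have $h_u(x),h_v(x)\ge\alpha^3$. Since $R\ge\alpha^{-9}$, both families contain a walk ending at $x$, except with negligible probability.

Suppose instead that $u$ and $v$ lie in a part from step 3. Then $h_u(U)\ge\mu$. The triangle inequality along a shortest path in that component gives
$$\|h_u-h_v\|_1=O\big(d^2\gamma^{-2}\sqrt\alpha\,\ln^{3/2}n\big).$$
This is negligible, hence at most $\mu/8$. Lemma 7(a) bounds the failure probability by $\delta$. $\square$

**Proof of Theorem 3.** The double cover of $G$ has vertices $(v,i)$ for $i\in\{0,1\}$. Each edge $uv$ lifts to the two edges $(u,i)(v,1-i)$. A probe to the cover costs one probe to $G$.

The tester picks $O(1/\varepsilon)$ random vertices $v$ and runs $\mathrm{Connect}_{\varepsilon/4}((v,0),(v,1))$ in the cover. It rejects if it finds a path. Such a path projects to an odd closed walk, so the error is one-sided.

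Let $G$ be $\varepsilon$-far from bipartite. Theorem 4 gives a partition of the cover that cuts at most $\varepsilon n/2$ edges. Number its parts, and let $\phi(v)$ be the number of the part containing $(v,0)$ minus the number of the part containing $(v,1)$.

If neither lift of $uv$ is cut, then $\phi(u)=-\phi(v)$. So the sign of $\phi$ properly 2-colours $G$ once we delete the edges with a cut lift and the edges at zeros of $\phi$. It follows that $\phi$ has more than $\varepsilon n/2$ zeros. At each zero, the procedure succeeds with probability at least $3/4$. $\square$

## 6. Proof of Theorem 1

Put
$$p=\frac{\varepsilon}{2d},\qquad \delta=\frac{c\,\varepsilon^2}{d\ln(d/\varepsilon)},\qquad s=\lceil1/\delta\rceil,$$
where the absolute constant $c>0$ is small enough that
$$\delta\le\frac{\varepsilon^2}{12d}\qquad\text{and}\qquad3\delta\ln\frac d\delta\le\frac{\varepsilon^2}{96d}.\tag{5}$$
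If $n<\max\{s,(200d/\varepsilon^2)^2\}$, read all of $G$ and answer according to a canonical spanning tree. Assume from now on that $n$ is at least this large.

### A forest with large components

We use the local Kruskal rule of [LRR]. Order the edges lexicographically. Put $e$ in $F$ if, in the graph of edges preceding $e$, the component of some endpoint of $e$ has fewer than $s$ vertices and misses the other endpoint. Two truncated searches decide this with $O(ds)$ probes.

The last edge of a cycle is never in $F$, so $F$ is a forest. If a component of $(V,F)$ had fewer than $s$ vertices, the first edge of $G$ leaving it would satisfy the rule, a contradiction. Hence $(V,F)$ has at most $\delta n$ components. These play the role of the contracted subtrees in [LSY].

### The algorithm

Using the shared random string, put each edge of $G$ into a set $E_p$ independently with probability $p$. Let $G'=(V,F\cup E_p)$. A probe to $G'$ is simulated with $O(ds)$ probes to $G$, treating the slots of absent edges as empty.

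On query $e=uv$:

1. If $e$ is an edge of $G'$, keep it.
2. Otherwise run $\mathrm{Connect}_\delta(u,v)$ **in $G'$**, using a portion of the random string reserved for $e$. Omit $e$ if a path is found, and keep it otherwise.

The answers are consistent with a single subgraph $G^*\supseteq G'$. The probe bound follows from Theorem 4. Every omitted edge has a replacement path of the stated length in $G'$. It remains to count the kept edges.

### Few edges are kept

The next lemma is in the spirit of the sampling lemma of Karger, Klein and Tarjan [KKT].

**Lemma 8.** With probability at least $1-e^{-\varepsilon^2n/(96d)}$, every partition of $V$ that cuts at most $\delta n$ edges of $G'$ cuts fewer than $\varepsilon n/3$ edges of $G$.

*Proof.* Let $\mathcal T$ be the family of sets $T\subseteq E(G)$ with $|T\triangle F|\le3\delta n$. This family does not depend on $E_p$, and
$$|\mathcal T|\le\Big(\frac{e\,dn}{3\delta n}\Big)^{3\delta n}\le(d/\delta)^{3\delta n}.$$
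Let $X(T)$ be the set of edges of $G$ joining different components of $(V,T)$.

If $|X(T)|\ge\varepsilon n/3$, then $|X(T)\cap E_p|$ has mean at least $\varepsilon^2n/(6d)\ge2\delta n$. By Chernoff's bound, it is at most $\delta n$ with probability at most $e^{-\varepsilon^2n/(48d)}$. By (5) and a union bound, with the stated probability every $T\in\mathcal T$ satisfies
$$|X(T)\cap E_p|\le\delta n\ \Longrightarrow\ |X(T)|<\varepsilon n/3.\tag{6}$$

Assume (6). Take a partition whose set $N$ of cut $G'$-edges has size at most $\delta n$. The forest $(V,F\setminus N)$ has at most $2\delta n$ components. Extend it to a maximal forest $T$ of $G'-N$. This adds at most $2\delta n$ edges, so $T\in\mathcal T$.

By maximality, $X(T)\cap E_p\subseteq N$. Hence (6) gives $|X(T)|<\varepsilon n/3$. Each component of $T$ lies inside one part, so $X(T)$ contains every edge of $G$ cut by the partition. $\square$

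Fix $E_p$, and consider the partition that Theorem 4 gives for $G'$. Every kept edge outside $F$ is of one of three kinds.

- **Edges of $E_p$.** Their expected number is at most $\varepsilon n/4$. By Chernoff's bound, it exceeds $\varepsilon n/3$ with probability at most $e^{-\varepsilon n/108}$.
- **Edges cut by the partition.** On the event of Lemma 8, there are fewer than $\varepsilon n/3$.
- **Edges inside a part for which Connect fails.** Given $E_p$, these failures are independent, and their expected number is at most $\delta dn/2\le\varepsilon n/4$. The same Chernoff bound applies.

Since $|F|<n$, we have $|E(G^*)|\le(1+\varepsilon)n$, except with probability at most $3e^{-\varepsilon^2n/(96d)}\le e^{-\sqrt n}$. This proves Theorem 1. $\square$

## 7. Proof of Theorem 2

For a large absolute constant $C'$, set
$$\gamma=\varepsilon/2,\qquad M=rd/\gamma,\qquad\mu=\gamma/8,\qquad q=\lceil80r/\gamma\rceil,\qquad Q=C'r\sqrt B/\mu .$$

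### The tester

**Phase 1.** Choose $r$ groups of $\lceil\alpha^{-4}\rceil$ independent uniformly random vertices. From each chosen vertex, run $\lceil\alpha^{-4}\rceil$ $\alpha$-walks, discarding those longer than $\Lambda$. Probe all slots of every endpoint.

**Phase 2.** Perform $\lceil12/\gamma\rceil$ independent trials. In each trial:

1. Choose a uniformly random vertex $x$.
2. Draw $q$ independent *seeds* from $h^\beta_x$, by running $\beta$-walks from $x$.
3. Run a fresh experiment on each of the $\binom q2$ pairs of seeds.

Reject if and only if the discovered subgraph has an $H$-minor. The error is one-sided.

Phase 1 makes $O(r\alpha^{-8}(\Lambda+d))=O(r\alpha^{-10})=O(r\sqrt n)$ probes. The experiments make $O(q^2Q\sqrt n/\gamma)=O(r^3d^2\varepsilon^{-6}\sqrt n)$ probes. The seed walks have expected total length $O(q/(\gamma\beta))$. If their total length exceeds $\sqrt n$, we stop and accept. This has negligible probability, so we ignore it below.

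Now let $G$ be $\varepsilon$-far from $H$-minor-free, and take the partition from Lemma 6.

### Case 1: $|U|\le\gamma n$

Let $J$ be a connected component of $H$. We claim that the pieces $S$ for which $G[S]$ has a $J$-minor cover more than $\gamma n$ vertices.

If $J$ is a single vertex, every piece qualifies, and the claim holds because $\gamma<1/2$. Otherwise suppose the claim fails. Delete the cut edges, the edges inside $U$, and the edges inside the qualifying pieces. This deletes at most $\gamma n+d\gamma n\le\varepsilon dn$ edges. The remaining graph has no $J$-minor and hence no $H$-minor, a contradiction.

Pieces have at most $\alpha^{-3}$ vertices, so more than $\gamma\alpha^3n$ pieces contain a $J$-minor.

Treat the components of $H$ in turn, assigning each its own group from Phase 1. After we exclude the fewer than $r$ pieces already used, at least $\gamma\alpha^3n/2$ suitable pieces remain. The group contains the centre $x$ of one of them, except with probability at most $e^{-\gamma/(2\alpha)}$.

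A walk from $x$ is retained and ends at a given $y\in\Gamma(x)$ with probability at least $\alpha^3-n^{-2}\ge\alpha^3/2$. So all of $G[\Gamma(x)]$ is discovered, except with probability at most $\alpha^{-3}e^{-1/(2\alpha)}$.

Both failure probabilities are negligible. The tester thus finds vertex-disjoint minors of all components of $H$, and rejects.

### Case 2: $|U|>\gamma n$

We show that a trial of Phase 2 finds a $K_r$-minor with probability at least $\gamma/6$. The tester then rejects with probability at least $1-e^{-2}$.

**Good starting vertices.** Let $\sigma(x)=\sum_yh^\beta_x(y)\|h_x-h_y\|_1$. A $\beta$-walk takes fewer than $1/\beta$ steps in expectation. From a uniformly random start, each step traverses any given edge with probability $2/(dn)$. The triangle inequality and Lemma 5(a) give
$$\frac1n\sum_x\sigma(x)\le\frac{2\sqrt{\alpha\ln n}}\beta=2\beta\sqrt{\ln n}.$$
Call $x\in U$ *good* if
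$$h_x(U)\ge\gamma/4,\qquad h^\beta_x(U)\ge\gamma/4,\qquad\sigma(x)\le8\beta\sqrt{\ln n}/\gamma .$$
By Lemma 5(b) and Markov's inequality, each condition excludes at most $\gamma n/4$ vertices of $U$. So the trial starts at a good vertex with probability at least $\gamma/4$. Fix such a vertex $x$.

**Good seeds.** Let
$$Y=\{y\in U:\ K_\beta(x,y)<4\tau\ \text{ and }\ \|h_x-h_y\|_1\le\gamma/128\}.$$
By Lemma 6(c) and Markov's inequality,
$$h_x^\beta(U\setminus Y)\le4\beta d^2\gamma^{-2}\ln n+128\sigma(x)/\gamma,$$
which is negligible. Hence $h^\beta_x(Y)\ge\gamma/8$.

The expected number of draws needed to obtain $r$ seeds in $Y$ is at most $8r/\gamma\le q/10$. So with probability at least $9/10$, at least $r$ seeds lie in $Y$.

Condition on which seeds lie in $Y$, and call the first $r$ of them $y_1,\dots,y_r$. They are independent with law $\nu=h^\beta_x(\,\cdot\mid Y)$. Moreover $\|\nu\|_2^2\le\|\nu\|_\infty\le32\beta\tau/\gamma$. Since $K$ has norm $1/\alpha$ and $\tau=\alpha^2$,
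$$\|K\nu\|_2^2\le32\beta/\gamma.\tag{7}$$

**The wanted intersections occur.** For all $i,j$, we have $h_{y_i}(U)\ge\gamma/4-\gamma/128\ge\mu$ and $\|h_{y_i}-h_{y_j}\|_1\le\gamma/64=\mu/8$.

Apply the rule of Lemma 7 independently to the experiment on each pair $\{i,j\}$. When it succeeds, it selects a walk $W_{ij}$ from $y_i$ and a walk $W_{ji}$ from $y_j$ that intersect. By the choice of $Q$, all $\binom r2$ applications succeed with probability at least $9/10$.

**The unwanted intersections do not occur.** A *clash* is an intersection of selected walks $W_{ij}$ and $W_{kl}$ with $i\ne k$ and $\{i,j\}\ne\{k,l\}$.

Given the seeds, these two walks come from independent experiments. By Lemma 7(b), the probability that both are selected and intersect is at most $D^2$ times the probability that two independent $\alpha$-walks from $y_i$ and $y_k$ intersect. The latter probability is at most $\sum_zK(y_i,z)K(y_k,z)$.

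Averaged over the independent seeds, this sum equals $\|K\nu\|_2^2$. By (7), the probability of any clash is at most $32r^4D^2\beta/\gamma$. This is negligible, hence at most $1/10$.

**The minor.** Suppose all selections succeed and there is no clash. For $i<j$, let $P_{ji}=W_{ji}$, and let $P_{ij}$ be the part of $W_{ij}$ strictly before its first visit to $W_{ji}$.

This part contains $y_i$. Indeed, $y_i$ lies on $W_{ik}$ for a third index $k$, and $W_{ik}$ is disjoint from $W_{ji}$.

Let $V_i$ be the set of vertices on the walks $P_{ij}$ for $j\ne i$.

- Each $V_i$ is connected in the discovered subgraph, since all these walks start at $y_i$.
- The sets $V_i$ are pairwise disjoint. The walks $P_{ij}$ and $P_{ji}$ are disjoint by construction, and any other overlap would be a clash.
- For $i<j$, the step of $W_{ij}$ that follows $P_{ij}$ is a discovered edge from $V_i$ to $V_j$.

So the discovered subgraph has a $K_r$-minor, and therefore an $H$-minor. The trial succeeds with probability at least $\frac\gamma4\cdot\frac9{10}\cdot\frac8{10}\ge\frac\gamma6$. This proves Theorem 2. $\square$

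## References

- **[ACLP]** R. Arviv, L. Chung, R. Levi, E. Pyne. Improved local computation algorithms for constructing spanners. RANDOM 2023. arXiv:2105.04847.
- **[BDKY]** I. Benjamini, H. Duminil-Copin, G. Kozma, A. Yadin. Disorder, entropy and harmonic functions. *Annals of Probability*, 2015.
- **[BSS]** I. Benjamini, O. Schramm, A. Shapira. Every minor-closed property of sparse graphs is testable. STOC 2008. arXiv:0801.2797.
- **[C+]** A. Czumaj, O. Goldreich, D. Ron, C. Seshadhri, A. Shapira, C. Sohler. Finding cycles and trees in sublinear time. *Random Structures & Algorithms*, 2014. arXiv:1007.4230.
- **[FLVW]** H. Fichtenberger, R. Levi, Y. Vasudev, M. Wötzel. A sublinear tester for outerplanarity (and other forbidden minors) with one-sided error. arXiv:1707.06126.
- **[FR]** Y. Fei, R. Rubinfeld. Testing bipartiteness in logarithmic rounds. arXiv:2606.13583.
- **[GR99]** O. Goldreich, D. Ron. A sublinear bipartiteness tester for bounded degree graphs. *Combinatorica*, 1999.
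- **[GR02]** O. Goldreich, D. Ron. Property testing in bounded degree graphs. *Algorithmica*, 2002.
- **[KKT]** D. Karger, P. Klein, R. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. *Journal of the ACM*, 1995.
- **[KSS]** A. Kumar, C. Seshadhri, A. Stolman. Finding forbidden minors in sublinear time. FOCS 2018. arXiv:1805.08187.
- **[LL]** C. Lenzen, R. Levi. A centralized local algorithm for the sparse spanning graph problem. ICALP 2018. arXiv:1703.05418.
- **[LMT]** R. Levi, M. Medina, O. Tubul. Nearly optimal local algorithms for constructing sparse spanners of clusterable graphs. RANDOM 2024.
- **[LRR]** R. Levi, D. Ron, R. Rubinfeld. Local algorithms for sparse spanning graphs. RANDOM 2014. arXiv:1402.3609.
- **[LSY]** Y. P. Liu, S. Sachdeva, Z. Yu. Short cycles via low-diameter decompositions. SODA 2019.
- **[MPX]** G. Miller, R. Peng, S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.
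- **[PRVY]** M. Parter, R. Rubinfeld, A. Vakilian, A. Yodpinyanee. Local computation algorithms for spanners. ITCS 2019. arXiv:1902.08266.
- **[PW]** P. Peng, Y. Wang. Local computation algorithms for (minimum) spanning trees on expander graphs. arXiv:2602.07394.
- **[Y]** Y. Yoshida. Bounded-width CSPs are testable with sublinear queries in the bounded-degree model. arXiv:2612.05371.
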